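\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Remark}[Theorem]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\bN{{\mathbf N}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}\def\cG{{\mathcal G}}\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}
\def\cW{{\mathcal W}}\def\cZ{{\mathcal Z}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}
\def\fn{{\mathfrak n}}\def\fv{{\mathfrak v}}
\def\e{{\varepsilon}}
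\def\Lip{\operatorname{Lip}}
\def\Aut{\operatorname{Aut}}
\def\pr{\operatorname{pr}}

\begin{document}

\title{Large invariant measures of higher rank actions\\ homotopic to Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $C^\infty$ action of $\ZZ^k$ on a torus or a nilmanifold, whose homotopy data is hyperbolic and has no rank one factor, has exactly one invariant measure projecting to Haar measure. We prove this, and show that the measure is absolutely continuous and makes the semi-conjugacy an isomorphism. We also show that such an algebraic action is never a topological factor of a smooth action in smaller dimension.

\medskip
\noindent{\bf Mathematics Subject Classification (2020).} 37C85, 37C40, 37D25, 37A35.\\
{\bf Keywords.} Higher rank action, measure rigidity, semi-conjugacy, entropy, normal forms.
\end{abstract}

\section{Introduction}
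\subsection{Background}

By a theorem of Franks \cite{Fr}, a diffeomorphism of a torus or a nilmanifold which is homotopic to a hyperbolic automorphism has this automorphism as a topological factor. An invariant measure is called \emph{large} if it projects to Haar measure. For a single map, large measures can be singular, and their Lyapunov exponents can differ from those of the automorphism.

For several commuting maps one expects rigidity. If the action contains an Anosov diffeomorphism and its linear part has no rank one factor, then the semi-conjugacy is a smooth conjugacy. This is due to Rodriguez Hertz and Wang \cite{RW}, after work of Fisher, Kalinin and Spatzier \cite{FKS}. Without an Anosov element the semi-conjugacy need not be injective, and the problem takes the following form:
\begin{center}
\emph{Is the large measure unique, and is it absolutely continuous?}
\end{center}
Positive answers are known under restrictions on the spectrum of the linear action.
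\begin{itemize}
\item For Cartan homotopy data, where $\ZZ^k$ acts on $\TT^{k+1}$, absolute continuity was proved by Kalinin and Katok \cite{KK} and uniqueness by Katok and Rodriguez Hertz \cite{KR1}.
\item Katok and Rodriguez Hertz \cite{KR2} proved absolute continuity for \emph{strongly simple} data on infranilmanifolds, meaning that the Lyapunov functionals are simple and pairwise non-proportional. They obtained uniqueness when moreover there are no resonances, which forces the manifold to be covered by a torus. They conjectured uniqueness for all strongly simple data \cite[Section 2.2]{KR2}.
\end{itemize}
The extension to low rank and high dimension was proposed as a program in \cite[Section 8.3]{KKR}. The results above rely on the coarse Lyapunov foliations being one-dimensional. An extension to certain cases without negatively proportional functionals is discussed in \cite{KR2}, with the details deferred.

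In this paper we answer the question for $C^\infty$ actions, with no restriction on multiplicities, proportionalities, resonances or Jordan blocks.

The starting point is an argument of Tahzibi and Zhang \cite[Proposition 3.1]{TZ} about derived from Anosov maps of $\TT^3$. They pull back a partition of the linear model through the semi-conjugacy. Entropy in the model provides exponentially many elements, a vanishing center exponent allows only subexponential distortion, and the two counts are incompatible. We apply this comparison along the kernel of a Lyapunov functional $\chi$, where the coarse Lyapunov direction of $\chi$ behaves as a center with vanishing exponents. This center has arbitrary dimension, so we count elements of a finite dimensional Lie group where \cite{TZ} counts segments. The outcome is that the semi-conjugacy has many symmetries along the center.

Several other ideas are borrowed. Obtaining symmetries from recurrence along $\ker\chi$ goes back to Katok and Spatzier \cite{KSp}, and to \cite{KK} in the non-uniform setting. Those arguments use returns with bounded derivative, and the counting lets us dispense with them. Exponential mixing near $\ker\chi$ is used in \cite{FKS,RW}. The choice of scale in Claim~\ref{c.decoupling} is in the spirit of the entropy decrement argument of \cite{T}. The degree argument in Section~\ref{s.unique} is a variant of the index argument of \cite{KR2}.

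\subsection{Statement of the results}

Let $X=\bN/\Lambda$ be a compact nilmanifold, where $\bN$ is a simply connected nilpotent Lie group with Lie algebra $\fn$. Let $m_X$ be its Haar probability measure. The results are already new for $X=\TT^d$. For an action $\rho:\ZZ^k\to\Aut(X)$, we use the same letter for the induced actions on $\bN$ and $\fn$. We say that
\begin{itemize}
\item $\rho$ is \emph{hyperbolic} if some $\rho(n)$ has no eigenvalue of modulus one on $\fn$;
\item $\rho$ has \emph{higher rank} if $\ZZ^k$ contains a copy of $\ZZ^2$ whose non-zero elements are ergodic for $m_X$.
\end{itemize}
The second condition is equivalent to the absence of rank one factors (see \cite{St,RW}).

Let $\alpha$ be an action of $\ZZ^k$ on a closed manifold $M$. A \emph{semi-conjugacy} is a continuous map $\pi:M\to X$ with $\pi\circ\alpha(n)=\rho(n)\circ\pi$ for all $n$. An $\alpha$-invariant probability measure $\mu$ is \emph{large} if $\pi_*\mu=m_X$. If $\pi$ is onto, large measures exist by the Markov--Kakutani theorem. When $\rho$ has higher rank, their ergodic components are large as well.

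If $M=X$ and $\pi$ is homotopic to the identity, we say that $\alpha$ has \emph{homotopy data} $\rho$. By Franks' theorem, this holds on a finite index subgroup whenever $\rho$ is hyperbolic and each $\alpha(n)$ is homotopic to $\rho(n)$.

\begin{theoremalph}\label{thm.A}
Let $\alpha$ be a $C^\infty$ action of $\ZZ^k$ on a nilmanifold $X$ whose homotopy data $\rho$ is hyperbolic and has higher rank. Then $\alpha$ has a unique large measure $\mu$. Moreover:
\begin{enumerate}
\item $\mu$ is absolutely continuous;
\item $\pi$ is injective on a set of full $\mu$-measure, so it is an isomorphism between $(\alpha,\mu)$ and $(\rho,m_X)$;
\item the derivative cocycle of $(\alpha,\mu)$ is measurably conjugate to the action of $\rho$ on $\fn$.
\end{enumerate}
\end{theoremalph}

The main step holds on any manifold and makes no homotopy assumption.

\begin{theoremalph}\label{thm.B}
Let $\alpha$ be a $C^\infty$ action of $\ZZ^k$ on a closed manifold $M$. Let $\pi:M\to X$ be a surjective semi-conjugacy to a hyperbolic higher rank action $\rho$, and let $\mu$ be an ergodic large measure. Then each Lyapunov functional of $\rho$ is a Lyapunov functional of $(\alpha,\mu)$, with at least the same multiplicity. In particular $\dim M\geq\dim X$.

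If $\dim M=\dim X$, then $\mu$ is absolutely continuous and the derivative cocycle is measurably conjugate to $\rho$.
\end{theoremalph}

\begin{Remark}
\begin{enumerate}
\item No hyperbolicity is assumed for $\alpha$ or for $\mu$, and $\alpha$ is not assumed to preserve a volume.
\item Rank one factors must be excluded, as a product of two dissipative Anosov diffeomorphisms of $\TT^2$ shows.
\item The results of \cite{KK,KR1,KR2} need only $C^{1+\text{H\"older}}$ or $C^2$ regularity. Our proof uses Taylor expansions of high order and does not cover those classes.
\end{enumerate}
\end{Remark}

\subsection{Consequences for abelian and non-abelian groups}

\subsubsection{Abelian actions}
Take a number field whose unit group has rank at least two. A torsion-free subgroup of finite index in the unit group gives a hyperbolic higher rank action on the associated torus. This action is strongly simple only if the field is totally real, while Theorem~\ref{thm.A} covers every such field. It also covers the symplectic actions $n\mapsto\rho(n)\oplus\rho(-n)^{T}$. In addition, it proves the conjecture of Katok and Rodriguez Hertz for $C^\infty$ actions.

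\begin{Corollary}\label{cor.infra}
Let a $C^\infty$ action of $\ZZ^k$ on an infranilmanifold be semi-conjugate, by a map homotopic to the identity, to a strongly simple hyperbolic affine action. Then it has a unique large measure.
\end{Corollary}

\subsubsection{Lattice actions}
For a non-amenable group, even the existence of an invariant measure requires an argument.

\begin{Corollary}\label{cor.group}
Let a group $\Gamma$ act on $X$ by $C^\infty$ diffeomorphisms. Assume that the action is semi-conjugate to $\rho:\Gamma\to\Aut(X)$ by a map homotopic to the identity, and that $\rho$ is hyperbolic and has higher rank on some subgroup $\ZZ^k\subset\Gamma$. Then $\Gamma$ preserves a unique probability measure projecting to $m_X$, and this measure is absolutely continuous.
\end{Corollary}

Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least two. Consider a $C^\infty$ action of $\Gamma$ on $X$ which lifts to $\bN$ and whose linear data contains a hyperbolic element. Brown, Rodriguez Hertz and Wang \cite{BRW1} construct the semi-conjugacy on a finite index subgroup. The proof of their smooth rigidity theorem, applied to the linear action, provides the required subgroup $\ZZ^k$. Averaging over cosets, we conclude that \emph{every such action preserves an absolutely continuous probability measure}. In the absence of an Anosov element, \cite{BRW1} obtains this for the standard representation of finite index subgroups of $SL(d,\ZZ)$.

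\subsubsection{Equivariant space-filling maps}
Fisher and Whyte \cite{FW} construct continuous equivariant maps from manifolds with lattice actions to tori. Fisher \cite[Question 7.11]{Fi} asks, for the standard representation of $SL(d,\ZZ)$, whether such a map can raise the dimension. The work on Zimmer's conjecture \cite{BFH} gives lower bounds for $\dim M$ which depend on the acting group. For smooth actions, Theorem~\ref{thm.B} gives the sharp bound $\dim M\geq\dim X$, however large the representation is. It uses only one hyperbolic higher rank abelian subgroup.

\section{Preliminaries}
Throughout, $\alpha,\rho,\pi,\mu$ are as in Theorem~\ref{thm.B}. The letter $N$ denotes a large integer, and constants $C$ never depend on $N$. We write $B_r$ for the closed ball of radius $r$ at the origin of a Euclidean space.

\subsection{Mutual information}
For finite partitions of $(M,\mu)$, put $I(\cA;\cB|\cC)=H(\cA|\cC)-H(\cA|\cB\vee\cC)$, and omit $\cC$ when it is trivial. This quantity is non-negative and increases when $\cA$ or $\cB$ is refined. It satisfies
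\[
I(\cA;\cB\vee\cC)=I(\cA;\cC)+I(\cA;\cB|\cC)\leq I(\cA;\cC)+H(\cB).
\]

\begin{Lemma}\label{l.fano}
Let $\Omega$ be a measurable set. Assume that for each $B\in\cB$, the elements of $\cA$ which meet $B\cap\Omega$ have total measure at most $\delta<1$. Then $I(\cA;\cB)\geq\mu(\Omega)\log(1/\delta)-\log2$.
\end{Lemma}
\begin{proof}
The number $I(\cA;\cB)$ is the relative entropy of the joint law on $\cA\times\cB$ with respect to the product law. The event $\{(A,B):A\cap B\cap\Omega\neq\emptyset\}$ has probability $a\geq\mu(\Omega)$ for the first law and at most $\delta$ for the second. Applying the log-sum inequality to this event and its complement gives $I(\cA;\cB)\geq a\log(a/\delta)+(1-a)\log(1-a)$.
\end{proof}

An \emph{$r$-partition} of a closed Riemannian manifold $Y$ is a Borel partition whose elements have diameter at most $r$ and contain an open ball of radius $r/4$. The Voronoi cells of a maximal $r/2$-separated set give one. An $r$-partition has at most $Cr^{-\dim Y}$ elements, and a set of diameter $r$ meets at most $C$ of them.

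\subsection{Actions by automorphisms of nilmanifolds}
Nilpotent groups carry right invariant metrics. Thus for each $z\in X$ the map $g\mapsto gz$ is a locally isometric covering $\bN\to X$.

There is a splitting $\fn=\bigoplus\fn_\chi$ such that the eigenvalues of $\rho(n)$ on $\fn_\chi$ have modulus $e^{\chi(n)}$. The linear forms $\chi$ on $\RR^k$ are the \emph{Lyapunov functionals} of $\rho$. They are non-zero, and $[\fn_\chi,\fn_{\chi'}]\subset\fn_{\chi+\chi'}$.

\begin{Theorem}[\cite{GS}]\label{thm.mixing}
Let $\ZZ^2$ act on $X$ by automorphisms $\rho(n)$ which are ergodic for $n\neq0$. There are $C,\sigma>0$ such that for all Lipschitz functions $\varphi,\psi$ and all $n\in\ZZ^2$,
\[
\Big|\int\varphi\cdot\psi\circ\rho(n)\,dm_X-\int\varphi\,dm_X\int\psi\,dm_X\Big|\leq Ce^{-\sigma\|n\|}\|\varphi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\end{Theorem}

The map $\pi$ is $\theta$-H\"older for some $\theta\in(0,1]$, which we fix. To see this, take $n$ with $\rho(n)$ hyperbolic. Two points at distance $\delta$ stay close under $\alpha(jn)$ for $|j|\leq c\log(1/\delta)$, where $c>0$ is a constant. Their images then stay close under $\rho(jn)$ for the same times. By hyperbolicity, the distance between the images is at most a fixed positive power of $\delta$.

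\subsection{Unstable manifolds and normal forms}\label{s.normal}
We use the Oseledets theorem for bounded measurable linear cocycles over an ergodic $\ZZ^k$-action \cite{BRW2}. It gives an invariant splitting, with subexponential angles, on whose summands vectors grow as $e^{\chi(n)+o(\|n\|)}$ for linear functionals $\chi$. The functionals of a cocycle, with multiplicity, are those of an invariant subbundle together with those of the quotient. Measurably conjugate bounded cocycles have the same functionals.

Call $b\in\ZZ^k$ \emph{regular} if evaluation at $b$ is injective on the set consisting of $0$ and the functionals of $\rho$ and of $(\alpha,\mu)$. For finitely many regular elements and almost every $x$, the intersection of their local unstable manifolds is near $x$ a smooth submanifold, tangent to the intersection of their unstable spaces \cite{KR2,BRW2}.

\begin{Theorem}[\cite{L,LY}]\label{thm.led}
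Let $\nu$ be an ergodic measure without zero exponents for a $C^2$ diffeomorphism $f$ of a closed manifold. If Pesin's entropy formula holds for both $f$ and $f^{-1}$, then $\nu$ is absolutely continuous.
\end{Theorem}

Fix a regular $b$ and put $f=\alpha(b)$, $A=\rho(b)$. Since $h_\mu(f)\geq h_{m_X}(A)>0$, some functionals of $(\alpha,\mu)$ are positive at $b$. Denote them by $\chi_1,\dots,\chi_l$, with $\lambda_i=\chi_i(b)$ increasing in $i$. Trivialize their Oseledets bundles measurably by Euclidean spaces $U_i$, and let $U=\bigoplus U_i$.

A monomial of degree $\beta_i$ in the variables of $U_i$ has \emph{weight} $\sum\beta_i\lambda_i$. A polynomial map $U\to U$ is \emph{sub-resonant} if its $U_i$-component contains only monomials of weight at most $\lambda_i$; constant terms are allowed. Such a map is block triangular with linear diagonal blocks. Those with invertible diagonal blocks form a finite dimensional Lie group $G_U$. Let $\|g\|$ be the maximum of $1$ and the moduli of the coefficients of $g$ and $g^{-1}$. Let $\Delta$ be the map which multiplies $U_i$ by $e^{\lambda_i}$.

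\begin{Theorem}[\cite{KS}, see also \cite{Me}]\label{thm.nf}
There is a measurable family of $C^\infty$ diffeomorphisms $\Phi_x:U\to W^u(x)$ onto the unstable manifolds of $f$ such that $\Phi_x(0)=x$, the derivative $D_0\Phi_x$ is the chosen trivialization, and
\[
P^n_x:=\Phi_{\alpha(n)x}^{-1}\circ\alpha(n)\circ\Phi_x\in G_U\qquad\text{for all $n\in\ZZ^k$ and almost every $x$.}
\]
\end{Theorem}

In \cite{KS} the measure is taken to be $f$-ergodic. The construction there is made orbit by orbit, and ergodicity serves to make the Lyapunov spectrum constant, which it is here.

Since $\mu$ is invariant, a finite measurable function evaluated at $\alpha(n)x$ is bounded outside a set of small measure, by a constant independent of $n$. We use this repeatedly, for instance for the $C^r$ norms of the maps $\Phi_x$ on a fixed ball.

For $l'\leq l$, view $E=U_1\oplus\dots\oplus U_{l'}$ as a quotient of $U$. Each $P\in G_U$ induces an element $\bar P$ of the analogous group $G_E$.

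\begin{Lemma}\label{l.growth}
\begin{enumerate}
\item Write $P_x^{-mb}=g_{x,m}\circ\Delta^{-m}$. Then $\frac1m\log\|g_{x,m}\|\to0$ in measure as $m\to+\infty$.
\item Assume that $\chi_1,\dots,\chi_{l'}$ are multiples of one functional $\chi$. If $\|n_N\|\leq CN$ and $|\chi(n_N)|\leq C$, then $\frac1N\log\|\bar P_x^{n_N}\|\to0$ in measure.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\cR_w$ be the span of the non-constant monomials of weight at most $w$. It is preserved by $\varphi\mapsto\varphi\circ P_x^n$. Fix an integer $r\geq w/\lambda_1$. Define $|\varphi|_x$ as the least norm of the $r$-jet at $x$ of a function $\tilde\varphi$ on $M$ such that $\tilde\varphi\circ\Phi_x$ and $\varphi$ have the same $r$-jet at $0$. This is a measurable family of norms on $\cR_w$. Each $\alpha(n)$ acts boundedly on jets, so the cocycle is bounded for these norms.

The filtration of $\cR_w$ by the order of vanishing at $0$ is invariant. On its graded pieces the cocycle is composition with $D_0P^n_x$, which preserves each $U_i$. Hence the norm of $\varphi\mapsto\varphi\circ P^n_x$ is at most
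\[
\exp\Big(\max_\beta\sum_i\beta_i\chi_i(n)+o(\|n\|)\Big),
\]
where $\beta$ runs over the multi-degrees occurring in $\cR_w$. For a fixed norm on $\cR_w$ the same bound holds, with $o(\|n\|)$ understood in measure.

The space $\cR_{\lambda_{l'}}$ contains the coordinates of $E$ and involves no other variables. Applying the bound to $\pm n_N$ gives (2).

Taking $w=\lambda_i$ for each $i$, we see that $g_{x,m}^{-1}=\Delta^{-m}\circ P^{mb}_{f^{-m}x}$ has subexponential coefficients. Its diagonal blocks have subexponential inverses by the Oseledets theorem. The coefficients of $g_{x,m}$ are polynomials in these data, which gives (1).
\end{proof}

\begin{Lemma}\label{l.chart}
Fix $t\geq1$. The following holds for all $x$ in a set whose measure tends to $1$ as $N\to\infty$. Let $0\leq j\leq tN$, and let $z\in M$ satisfy $d(f^{-i}z,f^{-i}x)\leq2e^{-N}$ for $0\leq i\leq j$. Then:
\begin{enumerate}
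\item $d(z,\Phi_x(B_1))\leq e^N d(f^{-j}z,f^{-j}x)$;
\item if $f^{-j}z$ lies in $W^u(f^{-j}x)$, within leaf distance $e^{-N/2}$ of $f^{-j}x$, then $z\in\Phi_x(B_1)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Use the Lyapunov charts of \cite[Part I, Section 2]{LY} with a small parameter $\e\leq1/(20t)$. Their inverse size and their distortion are bounded by a measurable function $\ell$ with $\ell\circ f^{\pm1}\leq e^\e\ell$. In the charts, $f$ differs by an $\e$-Lipschitz map from a linear map which preserves the splitting $\RR^u\oplus\RR^{cs}$ and has norm at most $e^\e$ on $\RR^{cs}$. The local unstable manifolds are $1$-Lipschitz graphs over $\RR^u$. A point of one graph whose image lies in the next chart is sent to the next graph.

Assume $\ell(x)\leq e^{\e N}$. Then $\ell\leq e^{N/10}$ along the orbit segment, so the points $f^{-i}z$ stay deep inside the charts. The distance to the graph, measured along $\RR^{cs}$, is multiplied at each step by at most $e^\e+2\e\leq e^{3\e}$. For large $N$, the point $z$ is therefore within $e^Nd(f^{-j}z,f^{-j}x)$ of a point $z^*$ of the graph at $x$. In case (2) we have $z^*=z$. The leaf distance from $z^*$ to $x$ is at most $e^{-N/2}$. Finally, $\Phi_x(B_1)$ contains the leaf ball of this radius on a set whose measure tends to $1$.
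\end{proof}

\section{Entropy and symmetries along a Lyapunov hyperplane: Proof of Theorem~\ref{thm.B}}\label{s.main}

We first attach to almost every point a map, its profile, which describes $\pi$ along one coarse Lyapunov direction. We then show that the profile has enough symmetries, and deduce Theorem~\ref{thm.B}.

\subsection{Profiles and their symmetries}
Fix a Lyapunov functional $\chi$ of $\rho$. A functional of $\rho$ or of $(\alpha,\mu)$ is \emph{slow} if it is a positive multiple of $\chi$. Call a regular $b$ \emph{adapted to $\chi$} if $\chi(b)>0$ and
\begin{equation}\label{e.gap}
\chi'(b)<\theta\chi''(b)\quad\text{whenever $\chi'$ is slow, $\chi''$ is not slow, and $\chi''(b)>0$.}
\end{equation}
Take a non-zero $a\in\ker\chi$ at which, among our finitely many functionals, only the multiples of $\chi$ vanish. Every regular $b$ with $\chi(b)>0$ and with direction close enough to that of $a$ is adapted.

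Fix an adapted $b$ and keep the notation of Section~\ref{s.normal}. The slow functionals of $(\alpha,\mu)$ are $\chi_1,\dots,\chi_{l'}$ for some $l'$, and we put $E=U_1\oplus\dots\oplus U_{l'}$. At this stage $E=0$ is allowed.

Let $\bN^s,\bN^u$ be the stable and unstable subgroups of $A$. The spaces $\fn_{\chi''}\subset\fn^u$ with $\chi''$ not slow span an ideal of $\fn^u$. Let $p:\bN^u\to V$ be the corresponding quotient. The Lie algebra $\fv$ of $V$ is identified with the sum of the slow spaces $\fn_{\chi'}$.

Let $\hat\pi_x:U\to\bN$ be the continuous map determined by $\hat\pi_x(0)=e$ and $\pi(\Phi_x(u))=\hat\pi_x(u)\,\pi(x)$. By uniqueness of lifts,
\begin{equation}\label{e.lift}
\hat\pi_{\alpha(n)x}\circ P_x^n=\rho(n)\circ\hat\pi_x.
\end{equation}

\begin{Lemma}
For almost every $x$, the map $\hat\pi_x$ takes values in $\bN^u$, and $p\circ\hat\pi_x$ factors through a continuous map $s_x:E\to V$.
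\end{Lemma}
\begin{proof}
By Lemma~\ref{l.growth}, along some sequence $m\to\infty$ both $\|g_{x,m}\|$ and the $C^1$ norm of $\Phi_{f^{-m}x}$ on $B_1$ are $e^{o(m)}$ for almost every $x$. By \eqref{e.lift},
\[
A^{-m}\hat\pi_x(u)=\hat\pi_{f^{-m}x}(g_{x,m}\Delta^{-m}u).
\]
This tends to $e$, so $\hat\pi_x(u)\in\bN^u$.

Let $u\neq u'$ have the same projection to $E$, and put $g=\hat\pi_x(u)\hat\pi_x(u')^{-1}$. The same formula and the H\"older continuity of $\pi$ give $|A^{-m}\log g|\leq e^{-\theta\lambda_{l'+1}m+o(m)}$. By \eqref{e.gap}, the slow components of $\log g$ vanish. Thus $p(g)=e$.
\end{proof}

We call $s_x$ the \emph{profile} at $x$. It satisfies $s_x(0)=e$ and
\begin{equation}\label{e.equiv}
s_{\alpha(n)x}\circ\bar P_x^n=\rho(n)\circ s_x.
\end{equation}

Regard the Lie algebra $\fg$ of $G_E$ as a space of polynomial vector fields on $E$, and write $e^{tY}$ for their flows. For a continuous $s:E\to V$ with $s(0)=e$, define
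\[
\fh(s)=\big\{(Y,\xi)\in\fg\oplus\fv:\ s(e^{tY}w)=s(w)\exp(t\xi)\text{ for all $(t,w)$ near $(0,0)$}\big\}.
\]
Let $\fv(s)$ be the projection of $\fh(s)$ to $\fv$.

\begin{Proposition}\label{p.key}
For almost every $x$, one has $\fv(s_x)=\fv$.
\end{Proposition}

We need a linear description of $\fh(s)$. Use exponential coordinates on $V$, and let $\xi^L$ be the left invariant vector field given by $\xi$. The distribution
\[
\partial(Y,\xi)=Ys-\xi^L\circ s
\]
depends linearly on $(Y,\xi)$, and it vanishes near $0$ if $(Y,\xi)\in\fh(s)$. Conversely, suppose it vanishes on an open ball. As long as the flow stays in this ball, we have $s\circ e^{tY}-s=\int_0^t\xi^L\circ s\circ e^{t'Y}dt'$, first as distributions and then pointwise by continuity. Hence $s(e^{tY}w)=s(w)\exp(t\xi)$ there.

Therefore $\fh(s)$ is the kernel of the map $(Y,\xi)\mapsto\partial(Y,\xi)|_{\operatorname{int}B_r}$ for every small enough $r$. In particular it is a vector space which depends measurably on $s$. It consists of the fields $(Y,\xi^L)$ whose flows preserve the closed graph of $s$ near $(0,e)$. By the commutator formula for flows, it is closed under brackets. So $\fv(s)$ is a subalgebra of $\fv$.

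The next lemma says that a shortage of exact symmetries constrains the approximate ones.

\begin{Lemma}\label{l.stable}
If $\fv(s)\neq\fv$, there are $R\geq1$ and a homomorphism $\omega:V\to\RR$ with derivative of norm one such that
\begin{equation}\label{e.stable}
|\omega(v)|\leq R\sup_{|w|\leq1}d\big(s(gw),s(w)v\big)
\end{equation}
for all $g\in G_E$ and $v\in V$ within distance $1/R$ of the identity.
\end{Lemma}
\begin{proof}
A proper subalgebra of a nilpotent Lie algebra lies in an ideal of codimension one. So we can choose $\omega$ vanishing on $\exp\fv(s)$. Choose $r<1$ such that $\partial$ vanishes on $\operatorname{int}B_{2r}$ for all elements of $\fh(s)$. Let $\fk$ be a linear complement of $\fh(s)$ in $\fg\oplus\fv$. By the inverse function theorem, any $(g,v)$ near the identity can be written as
\[
g=e^{Y_1}\circ e^{Y_2},\qquad v=\exp\xi_2\,\exp\xi_1,
\]
with small $(Y_1,\xi_1)\in\fh(s)$ and $(Y_2,\xi_2)\in\fk$.

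Let $\delta$ be the supremum in \eqref{e.stable}. For $|w|\leq r$ we have $s(gw)=s(e^{Y_2}w)\exp\xi_1$. Right invariance of the metric gives $d(s(e^{Y_2}w),s(w)\exp\xi_2)\leq\delta$. Integrate the difference of these two points against a smooth function $\varphi$ supported in $\operatorname{int}B_r$. Changing variables to move the flow onto $\varphi$ and expanding to first order, we obtain
\[
|\langle\partial(Y_2,\xi_2),\varphi\rangle|\leq C_\varphi\big(\delta+|(Y_2,\xi_2)|^2\big).
\]
Finitely many of the linear maps $\langle\partial(\cdot),\varphi\rangle$ separate the points of $\fk$. Hence $|(Y_2,\xi_2)|\leq C(\delta+|(Y_2,\xi_2)|^2)$. Near the identity the quadratic term is absorbed, and $|\omega(v)|=|\omega(\exp\xi_2)|\leq 2C\delta$.
\end{proof}

\subsection{Comparing profiles}
We compare profiles in two ways. First, $O(N)$ bits determine a profile with precision exponential in $N$.

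\begin{Lemma}\label{l.finite}
For each $S\geq1$ there is $K$ with the following property. For large $N$, there are a partition $\cJ$ of $M$ with $H(\cJ)\leq KN$ and a set $\Omega_N$, with $\mu(\Omega_N)\to1$, such that
\[
d(s_x(w),s_y(w))\leq e^{-SN}\qquad\text{for }|w|\leq e^N
\]
whenever $x,y\in\Omega_N$ lie in the same element of $\cJ$.
\end{Lemma}
\begin{proof}
Embed $M$ in a Euclidean space. Put $m=\lceil4N/\lambda_1\rceil$ and let $r$ be a large integer. Let $\Omega_N$ be the set where the $C^{r+1}$ norm of $\Phi_{f^{-m}x}$ and the $C^1$ norm of $g_{x,m}$, both on $B_1$, are at most $e^N$. By Lemma~\ref{l.growth}, $\mu(\Omega_N)\to1$.

For $x\in\Omega_N$, the map $P_x^{-mb}$ sends $B_{e^N}$ into $B_{e^{-2N}}$. In the identity $f^{-m}\circ\Phi_x=\Phi_{f^{-m}x}\circ P_x^{-mb}$, replace $\Phi_{f^{-m}x}$ by its Taylor polynomial of degree $r$. We get a polynomial $Q_x$ which is $e^{-rN}$-close to $f^{-m}\circ\Phi_x$ on $B_{e^N}$. Its degree is at most $C_r$ and its coefficients are at most $e^{C_rN}$.

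Partition $\Omega_N$ according to these coefficients, finely enough that $|Q_x-Q_y|\leq e^{-rN}$ on $B_{e^N}$ within each element. Add $M\setminus\Omega_N$ as one more element. This takes at most $e^{KN}$ elements, with $K$ depending on $r$.

For $x,y\in\Omega_N$ in one element, the maps $f^{-m}\Phi_x$ and $f^{-m}\Phi_y$ are $3e^{-rN}$-close on $B_{e^N}$, and their images have diameter at most $2e^{-N}$. Thus $A^{-m}\hat\pi_x$ and $A^{-m}\hat\pi_y$ are $Ce^{-\theta rN}$-close there. The Lipschitz constant of $A^m$ is at most $e^{CN}$, with $C$ independent of $r$. It suffices to take $r$ large.
\end{proof}

Second, two points which start very close and then travel together have almost the same unstable manifold. Their profiles then differ by an element of $G_E$ and a translation, up to a very small error.

\begin{Lemma}\label{l.tube}
For each $S\geq1$ there is $S'\geq1$ with the following property. Given $\e>0$ and an integer $t\geq S'$, there is a finite partition $\cK$ of $M$ and, for each large $N$, a set $\Omega_N'$ of measure at least $9/10$, for which the following holds. Let $x,y\in\Omega'_N$ lie in the same element of $\cK$ and satisfy
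\begin{equation}\label{e.together}
d(f^{-tN}x,f^{-tN}y)\leq e^{-S'N},\qquad d(f^{-i}x,f^{-i}y)\leq e^{-N}\quad(0\leq i\leq tN).
\end{equation}
Then there are $q\in G_E$ and $\hat v\in\bN^u$, both $\e$-close to the identity, such that
\[
d(\pi(y),\hat v\,\pi(x))\leq e^{-SN},\qquad d\big(s_x(qw),\,s_y(w)\,p(\hat v)\big)\leq e^{-SN}\quad(|w|\leq2).
\]
\end{Lemma}
\begin{proof}
Put $S_*=(S+1)/\theta$ and fix $r$ with $(r+1)\lambda_1>\lambda_l$. Let $m=m_0N$. The integer $m_0>2/\lambda_1$ will be chosen in terms of $S_*$, and then $S'>m_0$ in terms of $m_0$. Write $x_i=f^{-i}x$, and similarly for other points.

We take $\Omega_N'$ so that the following hold for its points $x$, with bounds independent of $N$.
\begin{itemize}
\item Lemma~\ref{l.chart} applies at $x$ and at $x_m$, and $\|g_{x,m}\|\leq e^{o(m)}$.
\item $f^{-i}\Phi_x(B_2)$ has diameter at most $Ce^{-\lambda_1i/2}$ for all $i\geq0$.
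\item $\Phi_{x_m}$ has bounded $C^{r+1}$ norm on $B_2$. The nearest point projection $\pr$ to $\Phi_{x_m}(B_2)$ is defined on a neighborhood of fixed size of $\Phi_{x_m}(B_1)$, and $\Phi_{x_m}^{-1}\circ\pr$ has bounded $C^{r+1}$ norm there.
\item $\Phi_x|_{B_3}$ belongs to a fixed compact set of $C^1$ embeddings. These embeddings are $C_1$-bi-Lipschitz for some $C_1$.
\end{itemize}
Define $\cK$ by cutting this compact set into finitely many pieces of $C^0$ diameter less than $\e'$, where $\e'$ is small in terms of $\e$ and $C_1$. The remaining points of $M$ form one more element.

\medskip\noindent\emph{Step 1: a change of coordinates.}
Let $z=\Phi_y(u)$ with $|u|\leq2$. For large $N$ we have $d(z_i,x_i)\leq2e^{-N}$ for $m\leq i\leq tN$. Also $d(z_{tN},x_{tN})\leq e^{-c_1S'N}$, where $c_1=\min(1,\lambda_1)/3$. By Lemma~\ref{l.chart}(1) at $x_m$,
\begin{equation}\label{e.proj}
d(z_m,\pr(z_m))\leq e^{(1-c_1S')N}.
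\end{equation}
The map $\psi=\Phi_{x_m}^{-1}\circ\pr\circ\,\Phi_{y_m}$ has bounded $C^{r+1}$ norm on a ball of fixed radius, and $|\psi(0)|\leq Ce^{-N}$. On $B_2$ put
\[
\Psi=(P_x^{-mb})^{-1}\circ\psi\circ P_y^{-mb}.
\]
Then $\Phi_x(\Psi(u))=f^m(\pr(z_m))$. Take $S'$ so large that $\Lip(f)^me^{(1-c_1S')N}\leq e^{-S_*N}$. By \eqref{e.proj},
\begin{equation}\label{e.close}
d(\Phi_y(u),\Phi_x(\Psi(u)))\leq e^{-S_*N}\qquad(|u|\leq2).
\end{equation}

\noindent\emph{Step 2: $\Psi$ is almost sub-resonant.}
We have $\Psi=\Delta^m\circ\hat\psi\circ\Delta^{-m}$ with $\hat\psi=g_{x,m}^{-1}\circ\psi\circ g_{y,m}$. The derivatives of $\hat\psi$ up to order $r+1$ are at most $e^{o(m)}$ on $\Delta^{-m}B_2$. Expand $\hat\psi$ at $0$ to order $r$. The conjugation multiplies a monomial of weight $w$ in the $U_i$-component by $e^{m(\lambda_i-w)}$. The remainder contributes at most $e^{m(\lambda_l-(r+1)\lambda_1)+o(m)}$.

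So all terms except the sub-resonant ones are exponentially small. Hence there is a sub-resonant polynomial $Q$ with $|\Psi-Q|\leq e^{-c_2m}$ on $B_2$, where $c_2>0$ depends only on the exponents. We choose $m_0\geq S_*/c_2$.

\medskip\noindent\emph{Step 3: $Q$ is close to the identity.}
The point $\pr(y_m)$ is at leaf distance at most $Ce^{-N}$ from $x_m$. By \eqref{e.proj} and \eqref{e.together}, its first $m$ iterates stay $2e^{-N}$-close to those of $x_m$. Lemma~\ref{l.chart}(2) gives $\Psi(0)\in B_1$.

By \eqref{e.close} and the choice of $\cK$, we have $|\Psi(u)-u|\leq2C_1\e'$ whenever $u\in B_2$ and $\Psi(u)\in B_3$. Since $B_2$ is connected, this inequality holds on all of $B_2$. Therefore the coefficients of $Q$ are as close as we wish to those of the identity. In particular $Q\in G_U$, and
\[
d(\Phi_y(u),\Phi_x(Qu))\leq Ce^{-S_*N}\qquad(|u|\leq2).
\]

\noindent\emph{Step 4: projection to $X$.}
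Let $\hat v=\hat\pi_x(Q(0))$, which is close to $e$. Apply $\pi$ to the last inequality. At $u=0$ we get $\pi(y)=g\hat v\,\pi(x)$ with $d(g,e)\leq Ce^{-(S+1)N}$. The maps $\hat\pi_y(\cdot)g\hat v$ and $\hat\pi_x\circ Q$ lift two $Ce^{-(S+1)N}$-close maps $B_2\to X$, and they are that close at $0$. Hence they are that close on $B_2$. Since $\hat\pi_y$ is bounded on $B_2$, removing $g$ changes only the constant. Now apply $p$ and take $q=\bar Q$.
\end{proof}

\subsection{The entropy argument}
Higher rank enters through the next lemma. Any $O(N)$ bits of information become almost independent of the algebraic factor after a suitable shift along $\ker\chi$.

\begin{Lemma}\label{l.indep}
For each integer $K\geq1$ there is $C_K$ such that the following holds for large $N$. Let $\cJ$ be a finite partition of $M$ with $H(\cJ)\leq KN$, and let $\cC$ be an $e^{-KN}$-partition of $X$. Then there is $n\in\ZZ^k$ with
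\[
\|n\|\leq C_KN,\qquad|\chi(n)|\leq C_K,\qquad I\big(\alpha(-n)\cJ;\pi^{-1}\cC\big)\leq N.
\]
\end{Lemma}
\begin{proof}
Take a unit vector $a\in\ker\chi$ in the plane spanned by the ergodic subgroup $\ZZ^2$. Let $J=2K$, and let $D$ be large in terms of $K$. For $1\leq j\leq J$, let $n_j\in\ZZ^2$ be a closest point to $D^jNa$.

For $Z\in\cC$ put $\varphi_Z=\max(0,1-e^{KN}d(\cdot,Z))$. Then $\int\varphi_Z\,dm_X\leq C_0m_X(Z)$, with $C_0$ depending only on $X$. Given $Z_1,\dots,Z_J\in\cC$, let
\[
\psi_j=\prod_{i\leq j}\varphi_{Z_i}\circ\rho(-n_i).
\]
For large $N$ the Lipschitz norm of $\psi_j$ is at most $e^{C(D^j+K)N}$, with $C$ independent of $D$. By Theorem~\ref{thm.mixing},
\[
\int\psi_{j+1}\,dm_X\leq C_0m_X(Z_{j+1})\int\psi_j\,dm_X+Ce^{-\sigma D^{j+1}N+C(D^j+2K)N}.
\]
Each $m_X(Z_i)$ is at least $C^{-1}e^{-KN\dim X}$. So for $D$ and $N$ large, the last term is less than $\prod_{i\leq J}m_X(Z_i)$. By induction on $j$,
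\[
m_X\Big(\bigcap_j\rho(n_j)Z_j\Big)\leq\int\psi_J\,dm_X\leq(C_0+1)^J\prod_jm_X(Z_j).
\]

Put $\cA_j=\alpha(n_j)\pi^{-1}\cC$. Since $\mu$ is large, we get $H(\bigvee\cA_j)\geq\sum H(\cA_j)-J\log(C_0+1)$. Therefore
\[
KN\geq H\big(\textstyle\bigvee_j\cA_j\big)-H\big(\bigvee_j\cA_j\,\big|\,\cJ\big)\geq\sum_jI(\cJ;\cA_j)-J\log(C_0+1).
\]
Some $j$ satisfies $I(\cJ;\cA_j)\leq N/2+\log(C_0+1)\leq N$. Take $n=n_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
By \eqref{e.equiv}, the set where $\fv(s_x)\neq\fv$ is invariant. Suppose, for a contradiction, that it has full measure. For fixed $R$, the existence of $\omega$ as in Lemma~\ref{l.stable} is a closed condition on $s$. So we can fix $R$ such that this condition holds for $s_x$ on a measurable set $\Omega''$ of measure at least $9/10$.

\medskip\noindent\emph{Constants and partitions.}
Fix $\lambda\in(0,1)$ smaller than all positive exponents of $A$, and put $\eta=\lambda/20$. Fix $c$ such that $f$ and $A$ are $e^{c-1}$-Lipschitz. Let $F=f^N$. Let $\cZ$ be the pull-back by $\pi$ of an $e^{-cN}$-partition of $X$. Let $\cP$ be the join of $\cZ$ with an $e^{-cN}$-partition of $M$. Then $H(\cP)\leq c'N$ for a constant $c'$. For an interval $J$ of integers, write $\cP_J=\bigvee_{i\in J}F^{-i}\cP$, and similarly for other partitions.

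Fix an integer $i_0>c'/\eta$. Choose integers $T_1<\dots<T_{i_0+1}=L$, independent of $N$, as follows. Start with $T_1\geq1/\eta$. Given $T_i$, let $S_i'$ be provided by Lemma~\ref{l.tube} for $S=cT_i+1$. Take for $T_{i+1}$ a multiple of $2T_i$ with
\begin{equation}\label{e.scales}
\eta T_{i+1}\geq(\dim M+1)S_i'.
\end{equation}

Let $\cJ$ and $\Omega_N$ be given by Lemma~\ref{l.finite} for $S=cL+2$. Choose an integer $K\geq cL$, independent of $N$, with $H(\cJ_{[0,L)})\leq KN$. Let $\cC$ be an $e^{-KN}$-partition of $X$. For $0\leq i<L$, the image under $A^{iN}$ of an element of $\cC$ has diameter at most $e^{-cN}$. Hence $H(\cZ_{[0,L)}|\pi^{-1}\cC)\leq CL$.

By Lemma~\ref{l.indep} there is $n=n_N$, with $\|n\|\leq CN$ and $|\chi(n)|\leq C$, such that the partition $\Sigma=\alpha(-n)\cJ_{[0,L)}$ satisfies
\begin{equation}\label{e.sigma}
I(\cZ_{[0,L)};\Sigma)\leq2N.
\end{equation}

\begin{Claim}\label{c.decoupling}
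For each large $N$ there are $i\leq i_0$, an integer $t\in[S_i',L]$ and a finite partition $\cW_0$ such that, with $T=T_i$ and $S'=S'_i$:
\begin{itemize}
\item $\cW_0$ refines $\alpha(-n)\cJ$;
\item any two points in one element of $\cW_0$ satisfy \eqref{e.together};
\item $I(\cZ_{[0,T)};\cW_0)\leq6\eta TN$.
\end{itemize}
\end{Claim}
\begin{proof}[Proof of Claim~\ref{c.decoupling}]
Tile $[0,L)$ by intervals $J$ of length $T_i$, and put $\phi_i=\sum_JH(\cP_J|\Sigma)$. Then $c'LN\geq\phi_1\geq\dots\geq\phi_{i_0+1}\geq0$. So $\phi_i-\phi_{i+1}\leq\eta LN$ for some $i\leq i_0$.

Write $T=T_i$ and $T_{i+1}=2rT$. By averaging, some tile $J$ of length $2rT$, made of consecutive tiles $J_1,\dots,J_{2r}$ of length $T$, satisfies
\[
\sum_jH(\cP_{J_j}|\Sigma)-H(\cP_J|\Sigma)\leq2r\eta TN.
\]
Let $t_0$ be the first integer of $J$. Let $\cD$ be the image under $F^{-t_0}$ of an $e^{-S'N}$-partition of $M$. By \eqref{e.scales}, $H(\cD)\leq2r\eta TN$. Put $\cB_j=\cD\vee\cP_{J_1}\vee\dots\vee\cP_{J_{j-1}}$. The chain rule gives
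\[
\sum_jH(\cP_{J_j}|\Sigma\vee\cB_j)=H(\cP_J|\Sigma\vee\cD)\geq H(\cP_J|\Sigma)-H(\cD).
\]
Consequently $\sum_jI(\cP_{J_j};\cB_j|\Sigma)\leq4r\eta TN$, and some term with $j>r$ is at most $4\eta TN$. Since $\cP$ refines $\cZ$, inequality \eqref{e.sigma} yields
\[
I(\cZ_{J_j};\Sigma\vee\cB_j)\leq2N+4\eta TN\leq6\eta TN.
\]

Put $t=(j-1)T\geq T_{i+1}/2\geq S'$ and $\cW_0=F^{t_0+t}(\Sigma\vee\cB_j)$. The third property follows from the invariance of $\mu$. The first holds because $t_0+t<L$. Finally, $\cW_0$ refines $F^{t_0+t}\cD$ and $\cP_{[-t,0)}$, which give the two conditions in \eqref{e.together}.
\end{proof}

Pass to a sequence $N\to\infty$ along which $T$ and $t$ are constant. Let $\cK$ and $\Omega_N'$ be given by Lemma~\ref{l.tube} for $S=cT+1$, for this $t$, and for $\e$ much smaller than $1/R$.

\medskip\noindent\emph{Subexponential distortion.}
We now use that the slow exponents vanish on $\ker\chi$. Let $\eta'>0$ be small. By Lemma~\ref{l.growth}(2), the set $\Omega_N'''$ where $\|\bar P_x^n\|\leq e^{\eta'N}$ has measure tending to $1$. Let $\cG$ be the partition which records the coefficients of $\bar P^n_x$ on this set with precision $e^{-C\eta'N}$, the complement being one element. Composition in $G_E$ is polynomial in the coefficients. So for a suitable $C$, depending only on $G_E$, the element
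\[
\kappa=(\bar P_x^n)^{-1}\circ\bar P_y^n
\]
tends to the identity as $N\to\infty$, uniformly over $x,y\in\Omega'''_N$ in a common element of $\cG$. The partition $\cG$ has $e^{O(\eta'N)}$ elements. Fix $\eta'$ so small that, for large $N$, we have $H(\cK\vee\cG)\leq N$ and $\bar P_x^n(B_2)\subset B_{e^N}$ on $\Omega_N'''$.

Put $\cW=\cW_0\vee\cK\vee\cG$ and $\Omega=\alpha(-n)\Omega_N\cap\Omega_N'\cap\Omega''\cap\Omega_N'''$. For large $N$,
\begin{equation}\label{e.upper}
\mu(\Omega)\geq1/2\qquad\text{and}\qquad I(\cZ_{[0,T)};\cW)\leq7\eta TN.
\end{equation}

\begin{Claim}\label{c.thin}
For each $W\in\cW$, the elements of $\cZ_{[0,T)}$ which meet $W\cap\Omega$ have total measure at most $Ce^{-\lambda TN}$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{c.thin}]
Fix $x\in W\cap\Omega$, and let $\omega$ be the homomorphism associated with $s_x$. Put $\delta=e^{-(cT+1)N}$ and take any $y\in W\cap\Omega$. By \eqref{e.equiv},
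\[
s_y(w)=\rho(-n)\,s_{\alpha(n)y}(\bar P_y^nw),\qquad s_x(\kappa w)=\rho(-n)\,s_{\alpha(n)x}(\bar P_y^nw).
\]
The points $\alpha(n)x$ and $\alpha(n)y$ lie in $\Omega_N$ and in one element of $\cJ$. Since $|\chi(n)|\leq C$ and $\|n\|\leq CN$, the Lipschitz constant of $\rho(-n)$ on $V$ is at most polynomial in $N$. Lemma~\ref{l.finite} thus gives $d(s_y(w),s_x(\kappa w))\leq\delta$ for $|w|\leq2$.

Let $q$ and $\hat v$ be given by Lemma~\ref{l.tube}. Combining the two comparisons, we find
\[
d\big(s_x(q\kappa^{-1}w),\,s_x(w)\,p(\hat v)\big)\leq2\delta\qquad(|w|\leq1).
\]
By \eqref{e.stable}, $|\omega(p(\hat v))|\leq2R\delta$. We also have $d(\pi(y),\hat v\,\pi(x))\leq\delta$.

Let $z$ lie in the element of $\cZ_{[0,T)}$ containing $y$. The $A$-orbits of $\pi(z)$ and $\hat v\,\pi(x)$ stay $2e^{-N}$-close up to time $TN$. Thus $\pi(z)=g\hat v\,\pi(x)$, where $d(A^ig,e)\leq2e^{-N}$ for $0\leq i\leq TN$. Write $g=g^sg^u$ with $g^s\in\bN^s$ and $g^u\in\bN^u$. Then $g^s$ and $A^{TN}g^u$ are close to $e$, so $d(g^u,e)\leq Ce^{-\lambda TN}$. As $\omega\circ p$ is a homomorphism, $\pi(z)$ belongs to
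\[
\big\{g_1g_2\,\pi(x):\ g_1\in\bN^s,\ g_2\in\bN^u,\ d(g_1,e)\leq1,\ d(g_2,e)\leq1,\ |\omega(p(g_2))|\leq Ce^{-\lambda TN}\big\}.
\]
This set does not depend on $y$ or $z$, and its Haar measure is at most $Ce^{-\lambda TN}$. The claim follows because $\pi_*\mu=m_X$.
\end{proof}

By Claim~\ref{c.thin} and Lemma~\ref{l.fano},
\[
I(\cZ_{[0,T)};\cW)\geq\tfrac12\lambda TN-C=10\eta TN-C.
\]
For large $N$ this contradicts \eqref{e.upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
Let $E_x=\{Y(0):(Y,\xi)\in\fh(s_x)\}\subset E$. If $(Y,\xi)\in\fh(s_x)$ and $Y(0)=0$, then $\exp(t\xi)=s_x(e^{tY}0)=e$ for small $t$, so $\xi=0$. Hence $Y(0)\mapsto\xi$ is a well defined linear map $L_x:E_x\to\fv$. It is measurable in $x$, and it is onto by Proposition~\ref{p.key}. By \eqref{e.equiv},
\[
D_0\bar P^n_x(E_x)=E_{\alpha(n)x},\qquad L_{\alpha(n)x}\circ D_0\bar P_x^n=\rho(n)\circ L_x.
\]
So $\rho|_\fv$ is measurably conjugate to a quotient of an invariant subbundle of the derivative cocycle on $E$. Its functionals therefore occur among those of $(\alpha,\mu)$, with at least the same multiplicities. As $\chi$ was arbitrary, the first assertion follows.

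Assume now that $\dim M=\dim X$. Then the two lists of functionals coincide, with multiplicities. For each $\chi$ we get $E_x=E$, and $L_x$ is an isomorphism. Taking the direct sum over the classes of positively proportional functionals conjugates the derivative cocycle to $\rho$.

In particular $f$ has no zero exponent. Since $|\det A|=1$, the sum of the positive exponents of $f$ and that of $f^{-1}$ both equal $h_{m_X}(A)$, and $h_{m_X}(A)\leq h_\mu(f)$. By Ruelle's inequality, almost every $f$-ergodic component of $\mu$ satisfies Pesin's formula for $f$ and for $f^{-1}$. Theorem~\ref{thm.led} shows that $\mu$ is absolutely continuous.
\end{proof}

\begin{Remark}\label{r.smooth}
If $\dim M=\dim X$, then $s_x$ is a $C^\infty$ diffeomorphism near $0$. Indeed, take $(Y_i,\xi_i)\in\fh(s_x)$, $1\leq i\leq j$, such that the $\xi_i$ form a basis of $\fv$. Then the $Y_i(0)$ form a basis of $E$. For small $t_i$,
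\[
s_x(e^{t_1Y_1}\cdots e^{t_jY_j}0)=\exp(t_j\xi_j)\cdots\exp(t_1\xi_1),
\]
and the $t_i$ are smooth local coordinates on both $E$ and $V$.
\end{Remark}

\section{Degree and uniqueness of the large measure: Proof of Theorem~\ref{thm.A}}\label{s.unique}

Now $M=X$ and $\pi$ is homotopic to the identity, hence onto. We show that $\pi$ has degree $\pm1$ on typical stable and unstable manifolds. This forces two such manifolds to meet whenever their base points have the same image.

Let $\bN'$ be a connected subgroup of $\bN$, of dimension $d'$. Call $x\in X$ \emph{$\bN'$-good} if there are continuous maps $\Phi:\RR^{d'}\to X$ and $\hat\pi:\RR^{d'}\to\bN'$, with $\Phi(0)=x$ and $\pi(\Phi(u))=\hat\pi(u)\,\pi(x)$, such that:
\begin{itemize}
\item $\hat\pi^{-1}(e)=\{0\}$, and the local degree of $\hat\pi$ at $0$ is $\pm1$;
\item there are closed discs $D_m$, containing $0$ in their interior, such that $\hat\pi(\partial D_m)$ leaves every compact set as $m\to\infty$.
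\end{itemize}

\begin{Proposition}\label{p.good}
Let $\mu$ be an ergodic large measure, let $b$ be regular, and let $\bN^u$ be the unstable subgroup of $\rho(b)$. Then $\mu$-almost every point is $\bN^u$-good.
\end{Proposition}
\begin{proof}
By Theorem~\ref{thm.B}, $(\alpha,\mu)$ and $\rho$ have the same functionals and multiplicities. Choose $b'\in\RR^k$, independent of $b$, such that non-proportional functionals have different ratios $\chi(b')/\chi(b)$. Let $\chi^1,\dots,\chi^j$ represent the proportionality classes of the functionals which are positive at $b$, ordered so that their ratios satisfy $r_1<\dots<r_j$.

At $a_i=b'-r_ib$ only the multiples of $\chi^i$ vanish, and $\chi^{i'}(a_i)$ has the sign of $i'-i$. Choose $b_i$ adapted to $\chi^i$, with direction close to that of $a_i$. Let $W_i$ be the germ at a typical point $x$ of the intersection of the local unstable manifolds of $\alpha(b)$ and $\alpha(b_i)$. It is tangent to the sum of the Oseledets spaces in the classes $\chi^i,\dots,\chi^j$.

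Comparing dimensions of intersections, we see that $W_1$ is the germ of the unstable manifold of $\alpha(b)$ and that $W_1\supset\dots\supset W_j\supset W_{j+1}:=\{x\}$. Let $\bN^u=\bN_1\supset\dots\supset\bN_{j+1}=\{e\}$ be the corresponding intersections of unstable subgroups. For $y$ near $x$, write $\pi(y)=\gamma(y)\pi(x)$ with $\gamma(y)$ near $e$. Then $\gamma(W_i)\subset\bN_i$.

\begin{Claim}\label{c.degree}
For each $i$, the point $x$ is an isolated preimage of $e$ under $\gamma:W_i\to\bN_i$, with local degree $\pm1$.
\end{Claim}
\begin{proof}[Proof of Claim~\ref{c.degree}]
We use downward induction, the case $i=j+1$ being trivial. Let $p_i$ and $V_i$ be the projection and the quotient group of Section~\ref{s.main} for $\chi^i$ and $b_i$. Then $p_i$ maps $\bN_i$ onto $V_i$ with kernel $\bN_{i+1}$.

By Remark~\ref{r.smooth}, $p_i\circ\gamma$ is smooth near $x$ on the unstable manifold of $\alpha(b_i)$, and its derivative is invertible on the Oseledets spaces in the class of $\chi^i$. So its restriction to $W_i$ is a submersion at $x$. The fiber over $e$ contains $W_{i+1}$ and has the same dimension, so the two germs agree.

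In suitable local coordinates, $\gamma|_{W_i}$ therefore has the form $(v,w)\mapsto(v,\phi(v,w))$, where $\phi(0,\cdot)=\gamma|_{W_{i+1}}$. The maps $(v,w)\mapsto(v,\phi(\tau v,w))$, for $0\leq\tau\leq1$, all have the same zeros. At $\tau=0$ we get the product of the identity with $\gamma|_{W_{i+1}}$, and the induction hypothesis applies.
\end{proof}

Now take the maps $\Phi_x$ and $\hat\pi_x$ associated with $b$. By the claim for $i=1$, there is a measurable $r(x)>0$ such that $0$ is the only preimage of $e$ under $\hat\pi_x$ in $B_{r(x)}$, and the local degree is $\pm1$. Let $\delta(x)>0$ be the minimum of $|\log\hat\pi_x|$ on $\partial B_{r(x)}$.

Along some sequence $m\to\infty$, the numbers $1/r(f^{-m}x)$, $1/\delta(f^{-m}x)$ and $\|g_{x,m}\|$ are at most $e^{o(m)}$ for almost every $x$. Along this sequence, the discs
\[
D_m=(P_x^{-mb})^{-1}\big(B_{r(f^{-m}x)}\big)
\]
eventually contain any given compact set. By \eqref{e.lift}, $0$ is the only preimage of $e$ in $D_m$, and $\min_{\partial D_m}|\log\hat\pi_x|\to\infty$.
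\end{proof}

\begin{Lemma}\label{l.meet}
Let $\bN_1,\bN_2$ be connected subgroups of $\bN$ with complementary Lie algebras. If $x_1$ is $\bN_1$-good, $x_2$ is $\bN_2$-good and $\pi(x_1)=\pi(x_2)$, then $x_1=x_2$.
\end{Lemma}
\begin{proof}
The map $(g_1,g_2)\mapsto g_1g_2^{-1}$ is a diffeomorphism from $\bN_1\times\bN_2$ to $\bN$. Indeed it is an injective local diffeomorphism, and its image is closed because it is an orbit of a unipotent algebraic group acting on an affine space.

Since $\pi$ is homotopic to the identity, there is a continuous map $\zeta:X\to\bN$ with $z=\zeta(z)\pi(z)$ for all $z$. Let $\Phi_i,\hat\pi_i$ be the maps attached to $x_i$. Then
\begin{equation}\label{e.zeta}
\Phi_i(u)=\zeta(\Phi_i(u))\,\hat\pi_i(u)\,\pi(x_1).
\end{equation}
Write $g^\tau=\exp(\tau\log g)$, and for $0\leq\tau\leq1$ define
\[
\Theta_\tau(u_1,u_2)=\zeta(\Phi_1(u_1))^{\tau}\;\hat\pi_1(u_1)\,\hat\pi_2(u_2)^{-1}\;\zeta(\Phi_2(u_2))^{-\tau}.
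\]
As $\zeta$ is bounded, the equation $\Theta_\tau=e$ confines $\hat\pi_1(u_1)$ and $\hat\pi_2(u_2)$ to a compact set independent of $\tau$. So it has no solution on the boundary of a product of two discs $D_m$ with $m$ large. On this product $\Theta_0$ has degree $\pm1$ over $e$. Hence $\Theta_1(u_1,u_2)=e$ for some $(u_1,u_2)$, that is,
\[
\zeta(\Phi_1(u_1))\,\hat\pi_1(u_1)=\zeta(\Phi_2(u_2))\,\hat\pi_2(u_2).
\]
By \eqref{e.zeta}, $\Phi_1(u_1)=\Phi_2(u_2)$. The factors $\zeta$ then cancel, so $\hat\pi_1(u_1)=\hat\pi_2(u_2)\in\bN_1\cap\bN_2=\{e\}$. Thus $u_1=0$ and $u_2=0$, which gives $x_1=x_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
Let $\mu,\mu'$ be ergodic large measures. By Theorem~\ref{thm.B} they have the same regular elements; fix one, $b$. Apply Proposition~\ref{p.good} to $\pm b$ and to both measures. We get a Borel set $Y$, of full measure for $\mu$ and for $\mu'$, whose points are both $\bN^u$-good and $\bN^s$-good.

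By Lemma~\ref{l.meet}, $\pi|_Y$ is injective. It is therefore a Borel isomorphism onto its image, and both measures equal $(\pi|_Y)^{-1}_*m_X$. Ergodic components of large measures are large, so this proves uniqueness and (2). Items (1) and (3) follow from Theorem~\ref{thm.B}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.infra}]
Pass to the canonical nilmanifold cover $X$. The lifts of the elements of the action form an extension of $\ZZ^k$ by the finite deck group. This extension contains a free abelian subgroup of finite index. The semi-conjugacy lifts to a map homotopic to the identity, which commutes with the deck group and intertwines this subgroup with an affine action.

A hyperbolic affine map has a finite non-empty set of fixed points. So after passing to a further finite index subgroup and conjugating by a translation, the affine action is by automorphisms. It has higher rank, since a rank one factor would give two proportional Lyapunov functionals. Distinct large measures have distinct deck invariant lifts, and these lifts are large. Theorem~\ref{thm.A} gives the conclusion.
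\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.group}]
Let $\mu$ be the large measure of the subgroup $\ZZ^k$. It suffices to show that $\mu$ is $\Gamma$-invariant. Fix a regular $b\in\ZZ^k$. For $\gamma\in\Gamma$, the measure $\alpha(\gamma)_*\mu$ projects to $m_X$ and is carried by $\rho(\gamma)\bN^s$-good points. If $\rho(\gamma)\fn^s$ is transverse to $\fn^u$, Lemma~\ref{l.meet} shows that $\mu$ and $\alpha(\gamma)_*\mu$ are carried by the same single point in almost every fiber of $\pi$. Thus $\alpha(\gamma)_*\mu=\mu$ for such $\gamma$.

Let $\Gamma^0$ be the preimage of the identity component of the Zariski closure of $\rho(\Gamma)$. It is a normal subgroup of finite index. Transversality defines a non-empty Zariski open subset $O$ of this component. For each $\gamma\in\Gamma^0$ there is $\gamma'\in\Gamma^0$ with $\rho(\gamma')\in O$ and $\rho(\gamma\gamma')\in O$. Hence $\Gamma^0$ preserves $\mu$.

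Finally, for any $\gamma\in\Gamma$, both $\mu$ and $\alpha(\gamma)_*\mu$ are large measures for $\ZZ^k\cap\Gamma^0$. They coincide by Theorem~\ref{thm.A}.
\end{proof}

\end{document}
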